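\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\phi}{\varphi}

\title[Very free curves on $\A^1$-connected varieties]
{Separable rational connectedness of $\A^1$-connected varieties}
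\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth projective variety in arbitrary characteristic
is separably rationally connected if and only if $R$-equivalence on it
is trivial over every separably closed field. In particular, every
$\A^1$-connected smooth projective variety is separably rationally
connected. It follows that the same is true of every smooth projective
specialization of a rational variety, in equal or mixed characteristic.
\end{abstract}
\maketitle

{\footnotesize \tableofcontents}

\section{Introduction}

Rational connectedness goes back to Campana \cite{Cam92} and to
Koll\'ar, Miyaoka and Mori \cite{KMM92}. For smooth projective varieties
in characteristic zero its different versions coincide. In positive
characteristic they diverge, and the main theorems of the subject
require the strongest one, separable rational connectedness.
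On the other hand, degeneration arguments and $\A^1$-homotopy theory
produce only chains of rational curves. This paper is about the passage
from such chains to very free curves.

Throughout, $k$ is a field with algebraic closure $\bar k$.
Varieties are geometrically integral and quasiprojective.

Let $X$ be a smooth variety of dimension $n\ge 1$. A morphism
$h\colon\PP^1_{\bar k}\to X_{\bar k}$ with
$h^*T_X\cong\bigoplus\cO(a_i)$ is called \emph{free} if all $a_i\ge0$,
and \emph{very free} if all $a_i\ge1$. We count the constant morphisms
among the free ones. A smooth projective variety is
\emph{separably rationally connected} exactly when it receives a very
free morphism, see \cite[IV.3.7]{Kol96}.

Given a field $K\supseteq k$, a \emph{chain} over $K$ from $x\in X(K)$
to $y\in X(K)$ is a sequence of $K$-morphisms
$g_1,\ldots,g_m\colon\PP^1_K\to X_K$, its \emph{links}, with
\[
g_1(0)=x,\qquad g_i(\infty)=g_{i+1}(0)\quad(1\le i<m),\qquad
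g_m(\infty)=y.
\]
Points joined by a chain are said to be \emph{$R$-equivalent} over $K$.
By a theorem of Asok and Morel \cite[Section 2.4]{AM11}, a smooth
projective variety $X$ is \emph{$\A^1$-connected} if and only if $X(K)$
consists of a single $R$-equivalence class for every finitely generated
separable extension $K$ of $k$. The reader may take this as a definition.

Smooth projective rational varieties, and more generally retract rational
ones, are $\A^1$-connected, see \cite{AM11} and \cite{KS15}. It is not
known whether an $\A^1$-connected smooth projective variety must be
retract rational, or even unirational. In characteristic zero it is at
least separably rationally connected, by \cite{KMM92}. That proof uses
generic smoothness, and in characteristic $p$ connectedness by chains
does not imply the existence of a very free curve. Counterexamples
include the Fermat surfaces of degree $p+1$ with $p\ge5$, which are
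unirational and of general type \cite{Shi74}, and the resolutions of
Koll\'ar's inseparable covers \cite{Kol95}. To our knowledge, it has
remained open whether $\A^1$-connectedness implies separable rational
connectedness in positive characteristic.

The closest earlier results are the following. Shen \cite{She10}
attached to a variety with free rational curves a subsheaf of the tangent
bundle, which has full rank exactly when the variety is separably
rationally connected. Tian \cite{Tia15} used this subsheaf and the
stability of the tangent bundle to pass from free to very free curves on
smooth Fano complete intersections. Starr, Tian and Zong
\cite{STZ22} and Starr and Tian \cite{ST19} combined this approach with
the construction of free curves from families of degree prime to $p$.
These criteria concern varieties of Picard number one. For an arbitrary
$\A^1$-connected smooth projective variety, \cite[Lemma 2.2]{Tot16}
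gives the vanishing of $H^0(X,\Omega^i_X)$ for $i>0$, which is one of
the consequences of separable rational connectedness.

We answer the question with the help of an infinitesimal condition on a
single chain. A \emph{vector field along a chain} $(g_1,\ldots,g_m)$ is a
tuple of sections $\sigma_i\in H^0(\PP^1,g_i^*T_X)$ with
$\sigma_i(\infty)=\sigma_{i+1}(0)$ for $i<m$. We call a chain from $x$ to
$y$ \emph{very free} if every vector of $T_xX$ is the initial value
$\sigma_1(0)$ of such a field with $\sigma_m(\infty)=0$. For $m=1$ this
is the usual notion. For $m>1$ we do not ask that the links be free, nor
that the deformations of the chain be unobstructed.

\begin{theorem}\label{mthm}
For a smooth projective variety $X$ over an arbitrary field $k$ the
following conditions are equivalent.
\begin{itemize}
\item[(a)] $X$ is separably rationally connected.
\item[(b)] For every separably closed field $K\supseteq k$, any two
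points of $X(K)$ are $R$-equivalent.
\item[(c)] Over some separable extension of $\bar k(X)$, the generic
point of $X_{\bar k}$ is $R$-equivalent to a point of $X(\bar k)$.
\item[(d)] There is a very free chain on $X_{\bar k}$.
\end{itemize}
In particular, every $\A^1$-connected smooth projective variety is
separably rationally connected.
\end{theorem}

\begin{remarks} $\,$\\
1. The new implication is (d)$\Rightarrow$(a). The implication
(a)$\Rightarrow$(b) is well known.

2. The Fermat surfaces above show that one can neither replace
`separably closed' by `algebraically closed' in (b), nor omit `separable'
in (c). Smoothness is needed as well, since a projective cone over an
elliptic curve satisfies (b).

3. The theorem does not decide whether $\A^1$-connected smooth projective
varieties are retract rational or unirational.
\end{remarks}

Our second subject is the behavior of rationality under reduction.

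\begin{question}
Suppose that the geometric generic fiber of a smooth projective family
over a discrete valuation ring is rational. How far from being rational
can the geometric special fiber be?
\end{question}

In residue characteristic zero it is rational, by Kontsevich and
Tschinkel \cite{KT19}; stable rationality was treated by Nicaise and
Shinder \cite{NS19}. Both proofs rest on weak factorization. In residue
characteristic $p$ the special fiber is ruled by Matsusaka's theorem,
see \cite[IV.1.6]{Kol96}, and it inherits triviality properties of
zero-cycles and of $R$-equivalence, see \cite{CTP16}.
Theorem \ref{mthm} provides it with very free curves, under a hypothesis
much weaker than rationality.

\begin{theorem}\label{thm:spec}
Let $A$ be a discrete valuation ring with residue field of characteristic
$p>0$, and let $\cX$ be a smooth projective $A$-scheme with geometrically
connected fibers. Assume that the geometric generic fiber is retract
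rational, or is $\A^1$-connected, or has a unirational parametrization of
degree prime to $p$. Then the special fiber is separably rationally
connected.
\end{theorem}

No condition is imposed on the Picard group, on the canonical class or on
the ramification of $A$. A more general statement is given in
Proposition \ref{prop:spec}.

The two theorems make the standard theory available for these varieties.
For instance, \cite[IV.3.8 and IV.3.9]{Kol96} and the main theorem of
\cite{dJS03} give the following.

\begin{corollary}
Let $X$ be a smooth projective variety over $k$. Suppose that
$X_{\bar k}$ is $\A^1$-connected, or that $X$ is the special fiber of a
family as in Theorem \ref{thm:spec}. Then:
\begin{itemize}
\item every finite subset of $X(\bar k)$ lies on a very free rational
curve;
\item $H^0(X,(\Omega^1_X)^{\otimes m})=0$ for all $m\ge1$;
\item if $k$ is the function field of a curve over an algebraically
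closed field, then $X(k)\neq\emptyset$.
\end{itemize}
\end{corollary}

\section{Free curves and combs}\label{sec:combs}

In this section $k$ is algebraically closed, $X$ is a smooth variety of
dimension $n$, not necessarily projective, and points are closed points.

Freeness is an open condition on the scheme $\Hom(\PP^1,X)$. At a free
morphism $h$ this scheme is smooth, and so is the evaluation map
$h\mapsto h(0)$. The fiber of the evaluation map has tangent space
$H^0(h^*T_X(-0))$ at $h$, the space of sections vanishing at $0$.
See \cite[II.1.7 and II.3.5]{Kol96} for these facts.

\begin{notation}
For a free morphism $h$ we let $P(h)\subseteq h^*T_X$ be the sum of the
summands of positive degree, and $\rho(h)$ its rank. The fiber
$P(h)_0\subseteq T_{h(0)}X$ is the image of the evaluation map
\[
H^0(\PP^1,h^*T_X(-\infty))\longrightarrow T_{h(0)}X.
\]
The quotient $h^*T_X/P(h)$ is a trivial bundle. Hence evaluation at $0$
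maps $H^0(\PP^1,h^*\Omega^1_X)$ isomorphically onto the annihilator of
$P(h)_0$. In particular,
\begin{equation}\label{eq:rho}
\rho(h)=n-\dim H^0(\PP^1,h^*\Omega^1_X),
\end{equation}
and $\rho$ is lower semicontinuous on the scheme of free morphisms.
We write $h'(0)\in T_{h(0)}X$ for the velocity of $h$ at $0$. Since
$T_{\PP^1}\cong\cO(2)$ has no nonzero map to a trivial bundle, one has
$h'(0)\in P(h)_0$.
\end{notation}

The next lemma is a version of the comb smoothing of Graber, Harris and
Starr \cite[Section 2]{GHS03}, in which we also keep track of $\rho$.

\begin{lemma}\label{lem:comb}
Let $g\colon\PP^1\to X$ be a morphism, let $b,t_1,\ldots,t_s$ be distinct
points of $\PP^1$, where $s\ge1$, and let $h_1,\ldots,h_s$ be free
morphisms with $h_i(0)=g(t_i)$. Set
\[
N=g^*T_X\oplus\cO,\qquad \xi_i=(h_i'(0),1)\in N_{t_i},
\]
and
\[
B=\{\alpha\in H^0(\PP^1,g^*\Omega^1_X)\mid
\alpha(t_i)\text{ vanishes on }P(h_i)_0\text{ for all }i\}.
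\]
Assume that, for each $j$, the only homomorphism $N\to\cO(-1)$ which
kills all $\xi_i$ with $i\ne j$ is zero. Then there is a free morphism
$h$ with $h(0)=g(b)$ and $\rho(h)\ge n-\dim B$.
\end{lemma}

\begin{proof}
In $Y=X\times\PP^1\times\PP^1$ consider the smooth rational curves
\[
C=\{(g(t),t,0)\mid t\in\PP^1\},\qquad
C_i=\{(h_i(u),t_i,u)\mid u\in\PP^1\}.
\]
The $C_i$ are pairwise disjoint, and $C_i$ meets $C$ in the single point
$q_i=(g(t_i),t_i,0)$, with a different tangent line. Thus
$\Gamma=C\cup C_1\cup\ldots\cup C_s$ is a connected nodal curve of
arithmetic genus zero. It is smooth at $q=(g(b),b,0)$. The normal bundle
of $C$ is $N$, and the tangent line of $C_i$ at $q_i$ has normal
direction $\xi_i$. The normal bundle of $C_i$ is $h_i^*T_X\oplus\cO$.

For $I\subseteq\{1,\ldots,s\}$ let $N_I\supseteq N$ be the sheaf of
rational sections of $N$ whose poles are simple, lie among the $t_i$ with
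$i\in I$, and have residue in $k\xi_i$. Then
$N_\Gamma|_C=N_{\{1,\ldots,s\}}$. Moreover, a section of $N_\Gamma$
smooths the node $q_i$ to first order if and only if its restriction to
$C$ has a pole at $t_i$; cf.\ \cite[Lemma 2.6]{GHS03}. Both assertions
hold in any characteristic. Indeed, in formal coordinates at $q_i$ the
ideal of $\Gamma$ is $(z_1z_2,z_3,\ldots)$ and that of $C$ is
$(z_2,z_3,\ldots)$, so that the normal vector dual to $z_1z_2$ restricts
to $z_1^{-1}\partial/\partial z_2$ on $C$.

By Serre duality, $H^1(N_I(-b))$ is dual to
\[
\Hom(N_I,\cO(-1))=
\{\phi\colon N\to\cO(-1)\mid\phi(\xi_i)=0\text{ for all }i\in I\}.
\]
By assumption this space is zero whenever $I$ omits at most one index.
It follows that $H^1(N_\Gamma|_C(-q))=0$, and that for each $j$ some
section of $N_\Gamma|_C(-q)$ has a pole at $t_j$. The bundle
$N_\Gamma|_{C_i}$ contains $h_i^*T_X\oplus\cO$ with torsion quotient,
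whence $H^1(N_\Gamma|_{C_i}(-q_i))=0$. The exact sequence
\[
0\to\bigoplus_i N_\Gamma|_{C_i}(-q_i)\to N_\Gamma(-q)\to
N_\Gamma|_C(-q)\to0
\]
now shows that $H^1(\Gamma,N_\Gamma(-q))=0$, and that each node is
smoothed to first order by a section of $N_\Gamma(-q)$.

Consequently, the Hilbert scheme of projective curves in $Y$ through $q$
is smooth at $[\Gamma]$, and a general member $\Gamma'$ of the component
containing $[\Gamma]$ is a smooth rational curve. By semicontinuity
$H^1(N_{\Gamma'}(-q))=0$. Hence $N_{\Gamma'}$ is globally generated, and
so is $T_Y|_{\Gamma'}$. Identify $(\Gamma',q)$ with $(\PP^1,0)$ and let
$h=\pr_X|_{\Gamma'}$. Then $h(0)=g(b)$, and $h$ is free because $h^*T_X$
is a direct summand of $T_Y|_{\Gamma'}$.

Finally, a section of $h_i^*\Omega^1_X$ is determined by its value at
$0$, and this value vanishes on $P(h_i)_0$. Therefore restriction to $C$
embeds $H^0(\Gamma,\pr_X^*\Omega^1_X)$ into $B$. By semicontinuity
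$\dim H^0(h^*\Omega^1_X)\le\dim B$ for a general $\Gamma'$, and we
conclude by \eqref{eq:rho}.
\end{proof}

\begin{notation}
For $y\in X$ we set
\[
D_y=\sum_h P(h)_0\subseteq T_yX,
\]
where $h$ runs over all free morphisms with $h(0)=y$. Such a morphism is
called \emph{maximal at $y$} if $P(h)_0=D_y$.
\end{notation}

Over a dense open subset of $X$ the spaces $D_y$ form the subbundle
introduced by Shen \cite{She10}, and part (a) below is modeled on his
construction. We need these spaces at all points of $X$, including those
where their dimension drops.

\begin{lemma}\label{lem:max}
Let $y$ be any point of $X$.
\begin{itemize}
\item[(a)] There exists a free morphism which is maximal at $y$.
In particular, if $D_y=T_yX$, then a very free curve passes through $y$.
\item[(b)] The vectors $(h'(0),1)$, with $h$ maximal at $y$, span
$D_y\oplus k$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Among the free morphisms sending $0$ to $y$ choose $h_1$ with the
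largest value of $\rho$, and let $h_2$ be any other one. Apply
Lemma \ref{lem:comb} to $h_1,h_2$ and the constant morphism $g$ with
value $y$. Its assumption holds since $N$ is trivial. We obtain a free
morphism $h$ with $h(0)=y$ and
\[
\rho(h)\ge\dim\bigl(P(h_1)_0+P(h_2)_0\bigr).
\]
By the choice of $h_1$ this forces $P(h_2)_0\subseteq P(h_1)_0$. So $h_1$
is maximal at $y$.

(b) By (a) and the semicontinuity of $\rho$, the morphisms maximal at $y$
form a nonempty open subset $M$ in the smooth scheme of free morphisms
with $h(0)=y$. Consider
\[
v\colon M\to D_y,\qquad h\mapsto h'(0).
\]
The differential of $v$ at $h$ sends $\sigma\in H^0(h^*T_X(-0))$ to its
derivative at $0$, so its image is $P(h)_0=D_y$. As $M$ is reduced, $v$
factors through the linear span of $v(M)$. Hence this span is $D_y$.
Replacing $h(u)$ by $h(\lambda u)$ with $\lambda\in k^*$ multiplies the
velocity by $\lambda$ and preserves maximality. Thus the span of the
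vectors $(h'(0),1)$ contains both $(0,1)$ and every $(h'(0),0)$.
\end{proof}

\section{From very free chains to very free curves}\label{sec:proof}

We keep the assumptions of Section \ref{sec:combs} up to the proof of
Theorem \ref{mthm}. The first step is to assemble the spaces $D_y$ along
an arbitrary rational curve.

\begin{lemma}\label{lem:subbundle}
For every morphism $g\colon\PP^1\to X$ there are a subbundle
$E_g\subseteq g^*T_X$ and a dense open subset $V\subseteq\PP^1$ such that
\[
D_{g(t)}\subseteq(E_g)_t\quad\text{for all }t\in\PP^1,
\]
with equality for $t\in V$.
\end{lemma}

\begin{proof}
Let $H$ be the scheme of pairs $(t,h)$ with $h$ free and $h(0)=g(t)$.
The projection $\pi\colon H\to\PP^1$ is a base change of the evaluation
map. So it is smooth, and $H$ is reduced. Since $H^1(h^*T_X(-\infty))=0$
for free $h$, the spaces $H^0(h^*T_X(-\infty))$ form a vector bundle
$\cE$ on $H$. Evaluation at $0$ gives a homomorphism
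\[
\varepsilon\colon\cE\to\pi^*g^*T_X
\]
whose image at $(t,h)$ is $P(h)_0$.

Let $r=\max_t\dim D_{g(t)}$. The locus $H^\circ\subseteq H$ where
$\varepsilon$ has rank $r$ is open, and it is nonempty by
Lemma \ref{lem:max}(a). Put $V=\pi(H^\circ)$. Over $H^\circ$ the image of
$\varepsilon$ is a subbundle, whose fiber at $(t,h)$ is $D_{g(t)}$. Its
two pullbacks to $H^\circ\times_VH^\circ$ agree at all closed points.
This fiber product is smooth, hence reduced, so the two pullbacks are
equal. By faithfully flat descent our subbundle comes from a subbundle of
$g^*T_X|_V$. The latter extends uniquely to a subbundle $E_g$ of
$g^*T_X$.

The composite $\cE\to\pi^*(g^*T_X/E_g)$ vanishes at every closed point of
$\pi^{-1}(V)$, by the definition of $D_{g(t)}$. Since $\pi$ is open,
$\pi^{-1}(V)$ is dense in $H$. Hence the composite vanishes on $H$. This
is the required inclusion.
\end{proof}

\begin{notation}
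We let $Q_g=g^*T_X/E_g$. This is a vector bundle on $\PP^1$.
\end{notation}

The following proposition is the main step. Free curves attached to $g$
can remove the obstructions lying in $E_g$, so a hypothesis on $Q_g$ alone
suffices for a smoothing.

\begin{proposition}\label{prop:trivial}
If $Q_g$ is globally generated, then $Q_g$ is trivial, and
$D_{g(b)}=(E_g)_b$ for every $b\in\PP^1$.
\end{proposition}

\begin{proof}
Fix $b\in\PP^1$ and let $r$ be the rank of $E_g$. By a \emph{tooth} we
mean a pair $(t,h)$ where $t\in V\setminus\{b\}$ and $h$ is maximal at
$g(t)$. Its \emph{direction} is the vector $(h'(0),1)$ in the fiber at $t$
of $N=g^*T_X\oplus\cO$.

Let $\phi\colon N\to\cO(-1)$ be a nonzero homomorphism. The quotient
$N/(E_g\oplus\cO)=Q_g$ is globally generated, so it has no nonzero map to
$\cO(-1)$. Hence $\phi$ is nonzero on $E_g\oplus\cO$, and therefore on
$D_{g(t)}\oplus k$ for all but finitely many $t\in V$. By
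Lemma \ref{lem:max}(b), over each such point $t\ne b$ there is a tooth
whose direction is not killed by $\phi$.

The space $\Hom(N,\cO(-1))$ has finite dimension. Choosing teeth one at a
time, we find a finite set of teeth over distinct points whose directions
are not all killed by any nonzero $\phi$. Choose a second set with the
same property over new points. The union of the two sets satisfies the
assumption of Lemma \ref{lem:comb}, and continues to do so when more teeth
are added over new points. We may thus assume that we have teeth
$(t_i,h_i)$, $i=1,\ldots,s$, which satisfy this assumption, with $s\ge1$
so large that
\[
H^0\bigl(\PP^1,E_g^\vee(-t_1-\ldots-t_s)\bigr)=0.
\]

Since $P(h_i)_0=(E_g)_{t_i}$, every element of the space $B$ of
Lemma \ref{lem:comb} restricts to zero on $E_g$. Thus
$B=H^0(Q_g^\vee)$. The bundle $Q_g$ is globally generated of rank $n-r$.
So $\dim B\le n-r$, with equality if and only if $Q_g$ is trivial.
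Lemma \ref{lem:comb} yields a free morphism $h$ with $h(0)=g(b)$ and
\[
r\le n-\dim B\le\rho(h)\le\dim D_{g(b)}\le r,
\]
where the last inequality comes from Lemma \ref{lem:subbundle}. All these
inequalities are therefore equalities, which proves both assertions.
\end{proof}

As in \cite{KMM92}, we now proceed along a chain one link at a time.
The vector fields along the chain take over the role played there by
generic smoothness.

\begin{proposition}\label{prop:chain}
If there is a very free chain on $X$ from $x$ to $y$, then a very free
rational curve passes through $y$.
\end{proposition}

\begin{proof}
Let $(g_1,\ldots,g_m)$ be the chain, and put $y_0=x$ and
$y_i=g_i(\infty)$. Let $\Sigma$ be the space of vector fields along the
chain with $\sigma_m(\infty)=0$. Denote by $W_0\subseteq T_{y_0}X$ the
space of their values $\sigma_1(0)$, and for $i\ge1$ by
$W_i\subseteq T_{y_i}X$ the space of their values $\sigma_i(\infty)$.
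We show by induction that
\begin{equation}\label{eq:ind}
W_i+D_{y_i}=T_{y_i}X,\qquad i=0,\ldots,m.
\end{equation}
For $i=0$ this holds because the chain is very free.

Suppose that \eqref{eq:ind} holds for $i-1$, and let $g=g_i$. The
components $\sigma_i$ of the elements of $\Sigma$ give global sections of
$Q_g$. Since $D_{y_{i-1}}\subseteq(E_g)_0$, these sections span the fiber
$(Q_g)_0$. Hence $Q_g$ has no summand of negative degree, that is, it is
globally generated. By Proposition \ref{prop:trivial} it is trivial, and
\[
(Q_g)_\infty=T_{y_i}X/D_{y_i}.
\]
Sections of a trivial bundle on $\PP^1$ which span one fiber span every
fiber. So $W_i$ maps onto $T_{y_i}X/D_{y_i}$, which is \eqref{eq:ind} for
$i$.

As $W_m=0$, we get $D_y=T_yX$. It remains to apply
Lemma \ref{lem:max}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm}]
(a)$\Rightarrow$(b). Let $x,y\in X(K)$. The very free morphisms $h$ with
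$h(0)=x$ and $h(\infty)=y$ form a $K$-scheme locally of finite type. It is
smooth because $H^1(h^*T_X\otimes\cO(-2))=0$, and for $x\ne y$ it is
nonempty by \cite[IV.3.9]{Kol96}. Since $K$ is separably closed, it has a
$K$-point.

(b)$\Rightarrow$(c). Take for $K$ a separable closure of $\bar k(X)$.

(c)$\Rightarrow$(d). We may assume that $k=\bar k$. A chain from the
generic point to a point $y\in X(k)$ is defined over a finitely generated
separable extension $K$ of $k(X)$. Spreading it out, we obtain a smooth
variety $M$ with function field $K$ and morphisms
\[
G_i\colon M\times\PP^1\to X,\qquad i=1,\ldots,m,
\]
such that $G_i(\cdot,\infty)=G_{i+1}(\cdot,0)$ for $i<m$, the morphism
$G_m(\cdot,\infty)$ is constant, and $a=G_1(\cdot,0)\colon M\to X$ induces
the inclusion $k(X)\subseteq K$. By separability, $a$ is smooth at some
point $\mu\in M(k)$. Consider the chain with links $g_i=G_i(\mu,\cdot)$.
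For $w\in T_\mu M$ the sections $\sigma_i=dG_i(w,0)$ form a vector field
along this chain, with $\sigma_1(0)=da(w)$ and $\sigma_m(\infty)=0$. Since
$da$ is surjective at $\mu$, the chain is very free.

(d)$\Rightarrow$(a). This is Proposition \ref{prop:chain}.

Finally, let $X$ be $\A^1$-connected. Then $X$ has a $k$-point, and this
point is $R$-equivalent to the generic point over $k(X)$. Extending
scalars to $\bar k(X)$ we obtain (c).
\end{proof}

\begin{remark}
Suppose that $X$ carries a family of chains, parametrized by a variety
$M$, whose two endpoints define a dominant separable morphism
$M\to X\times X$. The above argument shows that a general member of the
family is very free. Thus, for smooth projective varieties, the separable
version of rational chain connectedness is equivalent to separable
rational connectedness.
\end{remark}

\section{Specialization to positive characteristic}

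The following lemma is known, see \cite{Kol04} and \cite{Mad05}. We
include the short proof, since our residue fields are imperfect.

\begin{lemma}\label{lem:sp}
Let $O$ be a complete discrete valuation ring with fraction field $F$ and
residue field $\kappa$, and let $\cZ$ be a projective $O$-scheme. If two
points of $\cZ(O)$ are $R$-equivalent over $F$, then their reductions are
$R$-equivalent over $\kappa$ on the special fiber.
\end{lemma}

\begin{proof}
It is enough to treat a single link $g\colon\PP^1_F\to\cZ_F$. After
finitely many blowups $S\to\PP^1_O$ at closed points, $g$ extends to a
morphism $S\to\cZ$, see \cite[Theorem 9.2.7]{Liu02}. The sections $0$ and
$\infty$ lift to $S$ and meet the special fiber $S_\kappa$ in
$\kappa$-points. So it suffices to show that all $\kappa$-points of
$S_\kappa$ are $R$-equivalent.

This is clear for $\PP^1_O$. Let it hold for $S$, and let $S'\to S$ be the
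blowup of a closed point. Every nonconstant morphism
$\PP^1_\kappa\to S_\kappa$ lifts to $S'_\kappa$. As $S$ is regular, the
fiber of $S'\to S$ over a $\kappa$-point is either a $\kappa$-point or
$\PP^1_\kappa$. Hence the assertion holds for $S'$.
\end{proof}

\begin{notation}
Let $Y$ be a smooth projective variety over an algebraically closed field
$\bar F$. Consider the finite extensions $L$ of $\bar F(Y)$ over which the
generic point of $Y$ is $R$-equivalent to a point of $Y(\bar F)$. We let
$\delta(Y)$ be the greatest common divisor of their degrees, with
$\delta(Y)=0$ if there is no such extension. Thus $\delta(Y)>0$ for every
rationally chain connected $Y$.
\end{notation}

Degrees prime to $p$ were used to obtain separability after reduction in
\cite{STZ22} and \cite{ST19}, where this produces free curves.
Theorem \ref{mthm} allows us to apply the same principle to chains.

\begin{proposition}\label{prop:spec}
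Let $A$ be a discrete valuation ring with residue field $\kappa$ of
characteristic $p>0$. Let $\cX$ be a smooth projective $A$-scheme with
geometrically connected fibers, special fiber $X$ and geometric generic
fiber $Y$. If $p$ does not divide $\delta(Y)$, then $X$ is separably
rationally connected.
\end{proposition}

\begin{proof}
Let $F$ be the fraction field of $A$. By assumption there are an extension
of $\bar F(Y)$ of degree prime to $p$ and a chain over it from the generic
point to a point $y\in Y(\bar F)$. These data descend to a finite
extension of $F$. Replace $A$ by a discrete valuation ring of that
extension which dominates $A$. This changes $X$ only by an extension of
the ground field. We may therefore assume that $y\in\cX(F)=\cX(A)$, and
that the chain is defined over an extension $L$ of the function field $K$
of $\cX$, with $[L:K]$ prime to $p$. Let $x\in X(\kappa)$ be the reduction
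of $y$.

The local ring of $\cX$ at the generic point of $X$ is a discrete
valuation ring with fraction field $K$ and residue field $\kappa(X)$. Let
$\hat K$ be the corresponding completion of $K$. The $\hat K$-algebra
$L\otimes_K\hat K$ has dimension prime to $p$. Hence one of its residue
fields, say $L'$, has degree prime to $p$ over $\hat K$. Let $O$ be the
valuation ring of $L'$ and $\kappa'$ its residue field. Since $\hat K$ is
complete and discretely valued, $[\kappa':\kappa(X)]$ divides
$[L':\hat K]$, see \cite[Chapter II, \S2]{Ser79}. Thus
$\kappa'/\kappa(X)$ is separable.

The generic point of $\cX$ and the point $y$ define two points of
$\cX(O)$ which are $R$-equivalent over $L'$. Their reductions are the
generic point of $X$ and the point $x$. By Lemma \ref{lem:sp} these are
$R$-equivalent over $\kappa'$. They remain so over a compositum of
$\kappa'$ and $\bar\kappa(X)$, which is separable over $\bar\kappa(X)$.
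So $X$ satisfies condition (c) of Theorem \ref{mthm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
Let $Y$ be the geometric generic fiber and $\eta$ its generic point. If
$Y$ is $\A^1$-connected, then $\delta(Y)=1$. In the other two cases there
are a rational map $\psi\colon\PP^N\dashrightarrow Y$, an extension $L$ of
$\bar F(Y)$ of degree prime to $p$, and a point $z\in\PP^N(L)$ in the
domain of $\psi$ with $\psi(z)=\eta$. Namely, for a retraction we take
$L=\bar F(Y)$ and the image of $\eta$ under a rational section. For a
unirational parametrization we take $L=\bar F(\PP^N)$ and the generic
point of $\PP^N$.

Join $z$ by a line to a point $z_0\in\PP^N(\bar F)$ in the domain of
$\psi$. Since $Y$ is projective, the restriction of $\psi$ to this line
extends to a morphism $\PP^1_L\to Y_L$, which joins $\eta$ to $\psi(z_0)$.
So $\delta(Y)$ divides $[L:\bar F(Y)]$. In all cases $\delta(Y)$ is prime
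to $p$, and Proposition \ref{prop:spec} applies.
\end{proof}

\begin{thebibliography}{KMM92}

\bibitem[AM11]{AM11} A.~Asok and F.~Morel,
\emph{Smooth varieties up to $\A^1$-homotopy and algebraic
$h$-cobordisms}, Adv. Math. 227 (2011), 1990--2058.

\bibitem[Cam92]{Cam92} F.~Campana,
\emph{Connexit\'e rationnelle des vari\'et\'es de Fano},
Ann. Sci. \'Ec. Norm. Sup\'er. 25 (1992), 539--545.

\bibitem[CTP16]{CTP16} J.-L.~Colliot-Th\'el\`ene and A.~Pirutka,
\emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable},
Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 371--397.

\bibitem[dJS03]{dJS03} A.~J.~de Jong and J.~Starr,
\emph{Every rationally connected variety over the function field of a
curve has a rational point}, Amer. J. Math. 125 (2003), 567--580.

\bibitem[GHS03]{GHS03} T.~Graber, J.~Harris and J.~Starr,
\emph{Families of rationally connected varieties},
J. Amer. Math. Soc. 16 (2003), 57--67.

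\bibitem[KS15]{KS15} B.~Kahn and R.~Sujatha,
\emph{Birational geometry and localisation of categories},
Doc. Math., Extra vol. Merkurjev (2015), 277--334.

\bibitem[Kol95]{Kol95} J.~Koll\'ar,
\emph{Nonrational hypersurfaces},
J. Amer. Math. Soc. 8 (1995), 241--249.

\bibitem[Kol96]{Kol96} J.~Koll\'ar,
\emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol04]{Kol04} J.~Koll\'ar,
\emph{Specialization of zero cycles},
Publ. Res. Inst. Math. Sci. 40 (2004), 689--708.

\bibitem[KMM92]{KMM92} J.~Koll\'ar, Y.~Miyaoka and S.~Mori,
\emph{Rationally connected varieties},
J. Algebraic Geom. 1 (1992), 429--448.

\bibitem[KT19]{KT19} M.~Kontsevich and Yu.~Tschinkel,
\emph{Specialization of birational types},
Invent. Math. 217 (2019), 415--432.

\bibitem[Liu02]{Liu02} Q.~Liu,
\emph{Algebraic geometry and arithmetic curves},
Oxford University Press, 2002.

\bibitem[Mad05]{Mad05} D.~Madore,
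\emph{Sur la sp\'ecialisation de la R-\'equivalence}, preprint, 2005.

\bibitem[NS19]{NS19} J.~Nicaise and E.~Shinder,
\emph{The motivic nearby fiber and degeneration of stable rationality},
Invent. Math. 217 (2019), 377--413.

\bibitem[Ser79]{Ser79} J.-P.~Serre,
\emph{Local fields}, Springer, 1979.

\bibitem[She10]{She10} M.~Shen,
\emph{Foliations and rational connectedness in positive characteristic},
J. Algebraic Geom. 19 (2010), 531--553.

\bibitem[Shi74]{Shi74} T.~Shioda,
\emph{An example of unirational surfaces in characteristic $p$},
Math. Ann. 211 (1974), 233--236.

\bibitem[ST19]{ST19} J.~Starr and Z.~Tian,
\emph{Separable rational connectedness and weak approximation in positive
characteristic}, preprint, 2019.

\bibitem[STZ22]{STZ22} J.~Starr, Z.~Tian and R.~Zong,
\emph{Weak approximation for Fano complete intersections in positive
characteristic}, Ann. Inst. Fourier 72 (2022), 1503--1534.

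\bibitem[Tia15]{Tia15} Z.~Tian,
\emph{Separable rational connectedness and stability},
Contemp. Math. 654, Amer. Math. Soc., 2015, 155--159.

\bibitem[Tot16]{Tot16} B.~Totaro,
\emph{Hypersurfaces that are not stably rational},
J. Amer. Math. Soc. 29 (2016), 883--891.

\end{thebibliography}
\end{document}
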